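\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{openproblem}{Open Problem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Avoid}{\textnormal{\textsc{Avoid}}}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\FP}{\mathsf{FP}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\Range}{\mathrm{Range}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\Ot}{\widetilde{O}}

\title{Range Avoidance for $\NC^0$ Circuits\\ at Every Polynomial Stretch}
\author{Claude}
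\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the $\NC^0_k$-\Avoid{} problem we are given a circuit $C\colon\bits^n\to\bits^m$ whose outputs read at most $k$ inputs each, and we must find a string that $C$ never outputs. The best known polynomial-time algorithm, due to Guruswami, Lyu, and Yuan (SODA 2026), needs stretch about $m=n^{(k-1)/2}$, and nothing better was known with an $\NP$ oracle. At stretch $m=n+o(n)$, such an algorithm would construct rigid matrices.

We prove that $\NC^0_k$-\Avoid{} is in $\FP^\NP$ at stretch $m=n^{1+\eps}$, for all constants $k$ and $\eps>0$. The algorithm builds one hitting set that works against all such circuits, and also against adaptive decision trees. This gives static data structure problems in $\FP^\NP$ with $m$ queries that need space $m^{1-\eps}$ when a query makes $t$ bit probes, for any constant $t$. The trivial upper bound is $m$, and the exponent of $m$ in earlier explicit lower bounds was about $2/t$.

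The main ingredient is a counting algorithm. For any $\NC^0$ circuit of polynomial stretch, it computes the total Hamming weight of the outputs on $M$ given inputs in time $O(Mm^{1-\delta})+\poly(m)$, for a constant $\delta>0$.
\end{abstract}

\section{Introduction}

A circuit $C\colon\bits^n\to\bits^m$ of \emph{stretch} $m>n$ misses at least half of all $m$-bit strings. The Range Avoidance problem (\Avoid), defined by Kleinberg, Korten, Mitropolsky, and Papadimitriou~\cite{KKMP21}, asks for one of them. Korten~\cite{Kor21} showed that many explicit construction problems reduce to \Avoid, and that $\Avoid\in\FP^\NP$ is equivalent to exponential circuit lower bounds for $\E^\NP$. This led Ren, Santhanam, and Wang~\cite{RSW22} to study \Avoid{} for restricted circuit classes.

The simplest such class is $\NC^0_k$, in which every output reads at most $k$ inputs. Its difficulty depends on the stretch. At very small stretch it captures major open problems. Avoidance for $\NC^1$ circuits reduces to $\NC^0_4$-\Avoid{}~\cite{RSW22}, and so does the construction of rigid matrices and of optimal linear codes~\cite{GLW22}. Gajulapalli, Golovnev, Nagargoje, and Saraogi~\cite{GGNS23} showed that an $\FP^\NP$ algorithm for $\NC^0_3$-\Avoid{} at stretch $n+O(n^{2/3})$ would already give matrices that are rigid in Valiant's sense.

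The known algorithms live at the other end of the scale. Guruswami, Lyu, and Wang~\cite{GLW22} solved stretch $\Omega(n^{k-1})$ in $\FP^\NP$, and~\cite{GGNS23} solved stretch $n^{k-1}/\log n$ in $\FP$. Korten, Pitassi, and Impagliazzo~\cite{KPI25} brought the exponent down to about $k/2$. The current record is the $\FP$ algorithm of Guruswami, Lyu, and Yuan~\cite{GLY26} for stretch $O_k(n^{(k-1)/2}\log n)$. For $k\ge4$ and stretch $n^{1+\eps}$, the fastest known algorithms take time $2^{n^{1-\Theta(\eps/k)}}$~\cite{HLZ26,GLY26}.

There is evidence that an oracle is needed to go much further. Li, Ren, and Zhong~\cite{LRZ26} showed that a demi-bits generator in $\NC^0$ rules out polynomial-time algorithms for $\NC^0$-\Avoid{} at nearly the same stretch. Their result does not apply to $\FP^\NP$. The question of how small a stretch $\FP^\NP$ can handle was raised in~\cite{GGNS23}, and its main remaining case is the following.

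\begin{openproblem}\label{op:avoid}
Is $\NC^0_k$-\Avoid{} in $\FP^\NP$ at stretch $n^{o(k)}$? Is it in $\FP^\NP$ at a polynomial stretch that does not depend on $k$?
\end{openproblem}

The same gap appears in static data structures, as explained in~\cite{KPI25}. Consider a problem with $n$ input bits and $m=\poly(n)$ one-bit queries. A data structure that uses $s$ bits and makes $t$ non-adaptive probes per query is an $\NC^0_t$ circuit from $s$ bits to $m$ bits whose range contains all answer vectors. For constant $t$, a random problem needs space close to $m$~\cite{Mil93}. For explicit problems, cell sampling gives roughly $s\ge n(m/n)^{1/t}$~\cite{Sie04}, and the recent works~\cite{KPI25,GLY26} raise the exponent to about $2/t$. These bounds say nothing about space $n^{1.01}$ once $t$ is a large constant.

\begin{openproblem}\label{op:ds}
Find an explicit problem with $\poly(n)$ queries that needs a super-constant number of bit probes when the space is $n^{1.01}$.
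\end{openproblem}

\subsection{Our Results}

Our main result answers both parts of Open Problem~\ref{op:avoid}.

\begin{thm}\label{thm:avoid}
For all constants $k\ge1$ and $\eps>0$, $\NC^0_k$-\Avoid{} with stretch $m\ge n^{1+\eps}$ is in $\FP^\NP$.
\end{thm}

This improves the known stretch for every $k\ge4$. The algorithm is correct on all input lengths. It first builds a list of $\poly(m)$ strings without looking at the circuit, and no circuit with these parameters has the whole list in its range (Theorem~\ref{thm:hitting}). The list also defeats adaptive decision trees over moderately large alphabets. Using it as the set of answer vectors of a data structure problem, we get nearly maximal space lower bounds.

\begin{thm}\label{thm:ds}
Fix an integer $D\ge2$ and let $m=n^D$. For all constants $t\ge1$ and $\eps\in(0,1)$ there are $\gamma>0$ and a problem $f\colon\bits^n\to\bits^m$ in $\FP^\NP$ with the following property. For all large $n$, every data structure for $f$ with $t$ adaptive probes and word size at most $\gamma\log m$ uses more than $m^{1-\eps}$ cells.

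Moreover, a single problem, computable in time $n^{O(\log n)}$ with an $\NP$ oracle, has this property for all $t$ and $\eps$.
\end{thm}

The second part answers Open Problem~\ref{op:ds} for a problem computable in quasi-polynomial time with an $\NP$ oracle. For example, with $n^3$ queries and $n^{2.99}$ bits of space it needs $\omega(1)$ probes. The earlier bounds cited above hold for simple problems in $\mathsf P$, so they use a stronger notion of explicitness.

Both theorems rest on a new algorithm for counting \emph{satisfying pairs}, a task whose relevance to \Avoid{} was established in~\cite{RSW22,CHLR23}. We write $\wt$ for Hamming weight.

\begin{thm}\label{thm:count}
For all constants $k\ge1$ and $\eps>0$ there are $\delta>0$ and $c$ such that the following holds. Given an $\NC^0_k$ circuit $C\colon\bits^n\to\bits^m$ with $m\ge n^{1+\eps}$ and inputs $x_1,\dots,x_M\in\bits^n$, one can compute $\sum_{j}\wt(C(x_j))$ deterministically in time $O(Mm^{1-\delta}+m^c)$.
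\end{thm}

Thus the time spent per input is polynomially smaller than the number of outputs, whatever the wiring of the circuit. The exponents in our running times depend on $k$ and $\eps$ and are very large. Our results do not reach stretch $n+o(n)$, and they give no new rigid matrices.

\subsection{Proof Overview}

\paragraph{Counting satisfying pairs.}
Theorem~\ref{thm:count} reduces to the following task. We have a set $E$ of size at most $m$ and maps $\pi_1,\dots,\pi_K\colon E\to[n]$. For many tuples of tables $Y_1,\dots,Y_K\in\bits^n$, we want the total of the sums $\sum_{e\in E}\prod_iY_i(\pi_i(e))$. The hypergraph given by the $\pi_i$ is arbitrary, so it has no product structure for an algebraic algorithm to exploit. We create such structure by overlaying many instances.

Identify $E$ with a Boolean cube, and embed its coordinates as a block $B$ in a larger set of coordinates $U$. Each setting of the coordinates outside $B$ holds one instance. In this way many instances combine into a single sum $\sum_x\prod_iZ_i(x)$ over $x\in\bits^U$. Do this for $r=m^{\Omega(1)}$ different blocks $B_1,\dots,B_r$, with different instances each time, and consider
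\[
\sum_{x\in\bits^U}\ \prod_{i=1}^K\bigl(Z_i^1(x)+\dots+Z_i^r(x)\bigr).
\]
This expression contains all $r$ desired sums, but it uses only as many multiplications as one of them. The additions form a fixed linear map, and rectangular matrix multiplication applies that map to many vectors in almost linear time each. Overlaying instances and then cancelling the unwanted terms is the idea of Pan's trilinear aggregation~\cite{Pan78}.

It remains to subtract the mixed terms, in which the factors come from different blocks. We choose the blocks to form a Nisan--Wigderson design~\cite{NW94}, so any $K$ of them are nearly disjoint. After we fix their few common coordinates, a mixed term becomes a sum over a product of at least two \emph{axes}, and each map $\pi_i$ acts on just one axis. So the mixed terms have more product structure than the original sum, and we handle them recursively.

With several axes, a new kind of mixed term appears. Its factors agree on the choice of instance within each axis, but different axes make different choices. Such a term gains no axis. To handle it, we also require the blocks to overlap in a prescribed way. Then two of the factors ignore a common set of coordinates, their product has a small table, and we merge them into one factor. Every mixed term therefore has more axes or fewer factors, and a double induction gives polynomial savings.

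In the extreme case of $K$ axes, with each factor ignoring one axis, the sum counts hypercliques. Polynomial savings for that problem were found recently by Fischer~\cite{Fis26}, by Alman, Li, Pant, Pratt, and Williams~\cite{ALPPW26}, and, for $3$-uniform hypergraphs, by Chan, Itakura, Ma, and Yu~\cite{CIMY26}. We claim no novelty for that case, although our proof covers it. We need the opposite extreme of one axis and arbitrary maps. The new step is to reach it by aggregating along a design.

\paragraph{From counting to avoidance.}
Here we use Williams's algorithmic method~\cite{Wil13}, as adapted to explicit constructions in~\cite{AC19,BHPT20,RSW22,CHLR23}. Cut the transcript of a nondeterministic computation into rows of length $m$. If all rows lie in the range of one local circuit, then the circuit and the preimages form a short description of the transcript. The counting algorithm checks this description in less time than the computation itself takes.

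A diagonalization in the style of Fortnow and Santhanam~\cite{FS16} shows that some computation has no such short description. As in the refuters of Chen, Lyu, and Williams~\cite{CLW20}, an $\NP$ oracle can find it. The rows of its transcript are our list. We prove this reduction in full, because we need far more rows than columns and a list that does not depend on the circuit. No PCP is required, since our count is exact.

\subsection{Open Problems}

The remaining gap for $\NC^0$-\Avoid{} lies between stretch $n+o(n)$ and stretch $n^{1+\eps}$.

\begin{openproblem}
For every $k$, is there a constant $c_k$ such that $\NC^0_k$-\Avoid{} with stretch $c_kn$ is in $\FP^\NP$?
\end{openproblem}

Our counting algorithm enumerates the possible answers to the probes, and this limits the word size.

\begin{openproblem}
Does Theorem~\ref{thm:ds} hold for words of $O(\log m)$ bits with an arbitrary constant? Does it hold for a problem in $\FP$?
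\end{openproblem}

Finally, the reduction from rigidity in~\cite{GGNS23} passes through maps whose outputs are quadratic polynomials over $\mathbb F_2$. Our method does not apply to them.

\begin{openproblem}
Is degree-$2$-\Avoid{} with stretch $n^{1+\eps}$ in $\FP^\NP$?
\end{openproblem}

\subsection{Structure}

Section~\ref{sec:prelims} defines the models and states the fact about matrix multiplication that we use. Section~\ref{sec:count} gives the counting algorithm and proves Theorem~\ref{thm:count}. Section~\ref{sec:avoid} constructs the hitting set and derives Theorems~\ref{thm:avoid} and~\ref{thm:ds}.

\section{Preliminaries}\label{sec:prelims}

Logarithms are to base $2$, and $[n]=\{1,\dots,n\}$. For $x\in\bits^U$ and $B\subseteq U$, we write $x|_B$ for the restriction of $x$ to $B$. The \emph{fibers} of a map are the preimages of single points. A search problem is in $\FP^\NP$ if a deterministic polynomial-time algorithm with an $\NP$ oracle solves it.

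Running times refer to a word RAM with words of logarithmic length. A program has a fixed number of registers. Its instructions are the usual arithmetic and Boolean operations, conditional jumps, loads, and stores. A nondeterministic program can also guess a bit. Every integer in our algorithms fits in a constant number of words. Each algorithm uses an initial segment of memory whose length is at most proportional to its input length plus its running time.

\subsection{Local Maps and Data Structures}

\begin{definition}[Probe map]
Let $\Sigma=\bits^w$. A \emph{$(k,w)$-probe map} with $n$ cells and $m$ outputs is a function $C\colon\Sigma^n\to\bits^m$ in which each output $C_e$ is computed by a decision tree that adaptively reads $k$ cells. It is described by listing the address read at each internal node and the bit at each leaf. This takes $O(m2^{kw})$ words.
\end{definition}

A tree may read a cell twice or ignore what it reads. Hence we can increase $k$, $w$, or $n$ without changing the range. An $\NC^0_k$ circuit, given by the inputs and the truth table of each output, is a $(k,1)$-probe map.

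\begin{definition}[$\NC^0_k$-\Avoid]
Given an $\NC^0_k$ circuit $C\colon\bits^n\to\bits^m$ with $m>n$, find a string in $\bits^m\setminus\Range(C)$.
\end{definition}

\begin{definition}[Data structure]
A \emph{data structure} for $f\colon\bits^n\to\bits^m$ with $s$ cells, word size $w$, and $t$ probes is a $(t,w)$-probe map $C$ with $s$ cells such that $\Range(f)\subseteq\Range(C)$.
\end{definition}

This is the cell-probe model. An input $x$ is stored as any preimage of $f(x)$ under $C$, and the tree of $C_e$ answers query $e$. Neither preprocessing nor the query algorithm has to be efficient or uniform.

\subsection{Rectangular Matrix Multiplication}

Let $\omega(1,1,c)$ be the exponent of the bilinear complexity, over $\mathbb Q$, of multiplying a $P\times P$ matrix by a $P\times P^c$ matrix.

\begin{theorem}[{Lotti and Romani~\cite{LR83}; see also~\cite{HP98} and~\cite[Section~8]{Alm21}}]\label{thm:LR}
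As $c\to\infty$, the difference $\omega(1,1,c)-(c+1)$ tends to $0$.
\end{theorem}

\begin{corollary}\label{cor:mm}
For every $\beta>0$ there is a constant $c$ such that the integer product of a $P\times P$ matrix and a $P\times b$ matrix with entries in $\bits$ can be computed in time $O(bP^{1+\beta}+P^c)$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:LR} there are integers $c_0$ and $s\ge2$, and a rational bilinear algorithm that multiplies an $s\times s$ matrix by an $s\times s^{c_0}$ matrix with at most $s^{c_0+1+\beta}$ multiplications. Clear its denominators, pad $P$ to a power of $s$, and apply it recursively. This computes a known multiple of the product of a $P\times P$ and a $P\times P^{c_0}$ matrix. It takes $O(P^{c_0+1+\beta})$ operations, and the integers have $O(\log P)$ bits because the recursion has depth $O(\log P)$. Now process the $b$ columns in groups of $P^{c_0}$.
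\end{proof}

\section{Counting Satisfying Pairs}\label{sec:count}

We first define the family of sums over which the induction runs.

\begin{definition}[System]
Let $K\ge g\ge1$. A \emph{$(K,g)$-system} consists of nonempty finite sets $E_1,\dots,E_g$, called \emph{axes}, a surjection $\alpha\colon[K]\to[g]$, and explicitly listed maps $\pi_i\colon E_{\alpha(i)}\to V_i$ for $i\in[K]$. We call $i$ a \emph{factor} on axis $\alpha(i)$, and we call the elements of $V_i$ \emph{labels}. The \emph{domain} is $\Omega=E_1\times\dots\times E_g$. The system has \emph{slack} $\Delta$ if $|V_i|\le|E_{\alpha(i)}|/\Delta$ for all $i$.

An \emph{input} is a tuple $Y=(Y_1,\dots,Y_K)$ of tables $Y_i\colon V_i\times\prod_{a\ne\alpha(i)}E_a\to\bits$. Its \emph{value} is
\[
\val(Y)=\sum_{(e_1,\dots,e_g)\in\Omega}\ \prod_{i=1}^K Y_i\bigl(\pi_i(e_{\alpha(i)}),\,(e_a)_{a\ne\alpha(i)}\bigr).
\]
The \emph{total value} of a list of inputs is the sum of their values.
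\end{definition}

So a factor sees its own axis only through a label, and it sees the other axes in full. Each table has at most $|\Omega|/\Delta$ entries. We treat $K$ as a constant throughout.

Call a system \emph{$d$-normal} if it has slack $2^{2d}$, every axis is a cube $E_a=\bits^{\ell_a}$, and every axis has a factor whose map ignores the first $d$ bits. This factor is the \emph{leader} of the axis. The slack condition implies $\ell_a\ge2d$.

\begin{lemma}\label{lem:normal}
Consider a $(K,g)$-system with slack $2^{2d+1}$, and $M$ inputs to it. In time $O(M|\Omega|2^{-d})+\poly(|\Omega|)$, computing their total value reduces to computing the total value of $M$ inputs to a $d$-normal $(K,g)$-system with $\ell_a=\lceil\log|E_a|\rceil$.
\end{lemma}

\begin{proof}
Choose any factor on each axis as its leader. From each fiber of the leader's map, delete fewer than $2^d$ elements so that the size of the fiber becomes divisible by $2^d$. By the slack condition, this deletes at most a $2^{-d}$ fraction of the axis. At most $g2^{-d}|\Omega|$ points of $\Omega$ have a deleted coordinate. We list these points once and sum over them directly for each input.

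Next, add dummy elements to axis $a$ until its size is $2^{\ell_a}$. Every map on this axis sends all dummies to one new label. Extend all tables by zeros. Each axis carries a factor, so points with a dummy coordinate contribute nothing. Each label set at most doubles, so the new system has slack $2^{2d}$.

The number of dummies on an axis is divisible by $2^d$. Hence every fiber of the leader's map splits into groups of size $2^d$. Identify the axis with $\bits^{\ell_a}$ so that the last $\ell_a-d$ bits name the group. The system is now $d$-normal.

The new domain has size at most $2^g|\Omega|$. The correspondence between old and new table entries is the same for all inputs, so we tabulate it once. Rewriting the inputs then takes time $O(M|\Omega|2^{-2d})$.
\end{proof}

The next lemma supplies the design. It bounds intersections both from above and from below.

\begin{lemma}\label{lem:design}
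Fix $q\ge2$. Let $d$ be sufficiently large, let $d\le\ell=O(d)$, and let $r\le2^{d/(8q)}$. In time $2^{O(d)}$ one can find $z_1,\dots,z_r\in\Z_q^\ell$ such that, for all $\rho\ne\rho'$ and all $h\in\Z_q$, the equation $z_\rho(p)-z_{\rho'}(p)=h$ holds
\begin{enumerate}
\item[(1)] for at most $2\ell/q$ positions $p\in[\ell]$, and
\item[(2)] for at least $d/(2q)$ positions $p\in[d]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a vector in $\Z_q^\ell$ balanced if each residue occurs at most $2\ell/q$ times in it, and at least $d/(2q)$ times among its first $d$ entries. The negative of a balanced vector is balanced. By Chernoff's bound, the fraction of unbalanced vectors is at most
\[
qe^{-\ell/(3q)}+qe^{-d/(8q)}<2^{-d/(8q)}\le1/r
\]
for large $d$. Choose the $z_\rho$ one at a time by exhaustive search, keeping all differences balanced. Each earlier choice excludes less than a $1/r$ fraction of the vectors, so the search succeeds $r$ times.
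\end{proof}

We can now present the counting algorithm, which is summarized as Algorithm~\ref{alg:count}.

\begin{theorem}\label{thm:system}
For all integers $K\ge g\ge1$ and $\lambda\ge1$ there are $\delta>0$ and $c$ such that the following holds. Given an integer $\Delta\ge2$, a $(K,g)$-system with slack $\Delta$ and $|\Omega|\le\Delta^\lambda$, and $M$ inputs, one can compute their total value deterministically in time
\[
O\bigl(M|\Omega|\Delta^{-\delta}+\Delta^c\bigr).
\]
\end{theorem}

\begin{proof}
We use induction on $K$ and, for fixed $K$, downward induction on $g$. If $K=1$, then $\val(Y)=\sum_{v\in V_1}|\pi_1^{-1}(v)|\,Y_1(v)$. We compute the fiber sizes once, after which each input takes time $O(|\Omega|/\Delta)$.

Let $K\ge2$. Assume the theorem, for every $\lambda$, for $(K-1,1)$-systems and for $(K,g')$-systems with $g<g'\le K$. Implied constants below depend only on $K$, $g$, and $\lambda$. We may assume that $\Delta$ is large, since otherwise $|\Omega|=O(1)$.

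\paragraph{Parameters.}
Let $d$ be the integer with $2^{2d+1}\le\Delta<2^{2d+3}$. By Lemma~\ref{lem:normal}, we may assume that the system is $d$-normal, with $\ell_a\le\lambda(2d+3)+1\le6\lambda d$ for all $a$. This changes $|\Omega|$ by a constant factor. Put
\[
\ell=6\lambda d,\qquad q=12K\lambda,\qquad \kappa=6\lambda q,\qquad U=[\ell]\times\Z_q,\qquad P=2^{|U|}=2^{\kappa d}.
\]
Let $\delta_1\in(0,1]$ be an exponent for which the theorem holds for all $(K,g')$-systems with $g<g'\le K$, with $\kappa$ in place of $\lambda$. If $g=K$, take $\delta_1=1$. Let $\delta_2\in(0,1]$ be such an exponent for $(K-1,1)$-systems, with $2q\kappa$ in place of $\lambda$. Set
\[
\eta=\min\{\delta_1,\ \delta_2/(8q)\},\qquad r=\lfloor2^{\eta d/K}\rfloor .
\]

\paragraph{Blocks.}
Since $r\le2^{d/(8q)}$, Lemma~\ref{lem:design} gives vectors $z_1,\dots,z_r$. For $\rho\in[r]$ and $a\in[g]$, define the following subsets of $U$:
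\[
B_{\rho,a}=\{(p,\,z_\rho(p)+a):p\in[\ell_a]\},\qquad
D_{\rho,a}=\{(p,\,z_\rho(p)+a):p\in[d]\}.
\]
Because $g<q$ and $2\ell/q=d/K$, these sets have three properties.
\begin{enumerate}
\item[(B1)] For each $\rho$, the blocks $B_{\rho,1},\dots,B_{\rho,g}$ are disjoint.
\item[(B2)] For $\rho\ne\rho'$ and all $a,a'$, we have $|B_{\rho,a}\cap B_{\rho',a'}|\le d/K$.
\item[(B3)] For $\rho\ne\rho'$ and all $a,a'$, we have $|D_{\rho,a}\cap D_{\rho',a'}|\ge d/(2q)$.
\end{enumerate}
Order each block by $p$. Then, for $x\in\bits^U$, the restriction $x|_{B_{\rho,a}}$ is an element of $E_a$, and its first $d$ bits are $x|_{D_{\rho,a}}$. Let $R_\rho=U\setminus\bigcup_aB_{\rho,a}$. By (B1), each $\rho$ gives a bijection between $\bits^U$ and $\Omega\times\bits^{R_\rho}$.

\paragraph{Batches.}
Divide the inputs into $b$ batches of $rP/|\Omega|$ inputs each, filling the last batch with all-zero inputs. Put
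\begin{equation}\label{eq:W}
W=bP\le M|\Omega|/r+P.
\end{equation}
Within a batch, index the inputs as $Y^{\rho,\xi}$ with $\rho\in[r]$ and $\xi\in\bits^{R_\rho}$. Define $Z_i^\rho\colon\bits^U\to\bits$ by
\[
Z_i^\rho(x)=Y_i^{\rho,\,x|_{R_\rho}}\Bigl(\pi_i\bigl(x|_{B_{\rho,\alpha(i)}}\bigr),\ \bigl(x|_{B_{\rho,a}}\bigr)_{a\ne\alpha(i)}\Bigr).
\]
We never write these functions out in full. We use two facts about them.
\begin{enumerate}
\item[(Z1)] The value $Z_i^\rho(x)$ is determined by the pair $\bigl(\pi_i(x|_{B}),\,x|_{U\setminus B}\bigr)$, where $B=B_{\rho,\alpha(i)}$. There are at most $P2^{-2d}$ such pairs. The table indexed by them, which we call the \emph{short table} of $Z_i^\rho$, consists of entries of the inputs.
\item[(Z2)] If $i$ is the leader of axis $a$, then $Z_i^\rho$ does not depend on the coordinates in $D_{\rho,a}$.
\end{enumerate}

For $\vec\rho=(\rho_1,\dots,\rho_K)\in[r]^K$, let
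\[
S(\vec\rho)=\sum_{\text{batches}}\ \sum_{x\in\bits^U}\ \prod_{i=1}^KZ_i^{\rho_i}(x).
\]
By the bijections above, the total value of the inputs is $\sum_\rho S(\rho,\dots,\rho)$. Expanding a product of sums gives
\begin{equation}\label{eq:aggregate}
\sum_{\rho=1}^rS(\rho,\dots,\rho)
=\sum_{\text{batches}}\ \sum_{x\in\bits^U}\ \prod_{i=1}^K\Bigl(\sum_{\rho=1}^rZ_i^\rho(x)\Bigr)
\;-\sum_{\vec\rho\text{ not constant}}S(\vec\rho).
\end{equation}
We compute each term on the right. All index maps used below are the same for every batch. We tabulate them once in time $2^{O(d)}$, after which any table entry can be fetched in constant time.

\paragraph{The aggregated term.}
Fix $i$. In one batch, the short tables of $Z_i^1,\dots,Z_i^r$ together form a vector of length at most $rP2^{-2d}\le P$. The vector $\bigl(\sum_\rho Z_i^\rho(x)\bigr)_x$ is its image under a $0/1$ matrix with $P$ rows, and this matrix does not depend on the batch. Apply Corollary~\ref{cor:mm} with $\beta=\eta/(2K\kappa)$ and one column per batch. Then multiply the $K$ results entry by entry and add up. The first term on the right of~\eqref{eq:aggregate} therefore takes time
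\begin{equation}\label{eq:main}
O\bigl(W2^{\eta d/(2K)}\bigr)+2^{O(d)}.
\end{equation}

We next show that each $S(\vec\rho)$ with $\vec\rho$ not constant takes time
\begin{equation}\label{eq:mixed}
O\bigl(W2^{-\eta d}\bigr)+2^{O(d)}.
\end{equation}

\paragraph{Case 1: two factors on the same axis have different indices $\rho_i$.}
Let $j(i)=(\rho_i,\alpha(i))$ and $J=\{j(i):i\in[K]\}$. Then $g'=|J|$ satisfies $g<g'\le K$. For $j\in J$, let
\[
B'_j=B_j\setminus\bigcup_{j'\in J\setminus\{j\}}B_{j'}.
\]
By (B1) and (B2), we have $|B_j\setminus B'_j|\le d$. Fix an assignment $\sigma$ to all coordinates outside $\bigcup_jB'_j$. The points $x$ that extend $\sigma$ form the product set $\Omega'=\prod_{j\in J}\bits^{B'_j}$.

Consider factor $i$ on this set. The block $B_{j(i)}$ contains $B'_{j(i)}$ and is disjoint from every other $B'_j$. So the label $\pi_i(x|_{B_{j(i)}})$ is a function $\pi'_i$ of $x|_{B'_{j(i)}}$ alone. Likewise, $x|_{U\setminus B_{j(i)}}$ is determined by the restrictions of $x$ to the other sets $B'_j$. By (Z1), the sum of $\prod_iZ_i^{\rho_i}(x)$ over $\Omega'$ is therefore the value of an input to the $(K,g')$-system with axes $\bits^{B'_j}$ and maps $\pi'_i$.

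This system has slack $2^d$, because
\[
|V_i|\le2^{\ell_{\alpha(i)}-2d}\le2^{|B'_{j(i)}|-d}.
\]
Its domain has size $|\Omega'|\le P=(2^d)^\kappa$. The system depends on $\vec\rho$ and $\sigma$ but not on the batch, and each batch supplies one input. Writing down these $b$ inputs takes time $O(b|\Omega'|2^{-d})$. By induction, their total value takes time $O(b|\Omega'|2^{-\delta_1d})+2^{O(d)}$. Summing over the $P/|\Omega'|$ choices of $\sigma$ gives~\eqref{eq:mixed}.

\paragraph{Case 2: on each axis, all factors have the same index.}
Since $\vec\rho$ is not constant, there are two axes $a\ne a'$ whose leaders $i$ and $i'$ satisfy $\rho_i\ne\rho_{i'}$. Let $D=D_{\rho_i,a}\cap D_{\rho_{i'},a'}$ and $d'=\lceil d/(2q)\rceil$. By (B3), we have $|D|\ge d'$. By (Z2), the product $Z_i^{\rho_i}Z_{i'}^{\rho_{i'}}$ is a function of $x|_{U\setminus D}$.

Form a $(K-1,1)$-system whose only axis is $\bits^U$. One factor stands for this product and has the map $x\mapsto x|_{U\setminus D}$. Each of the other $K-2$ factors has the map that sends $x$ to its pair from (Z1). This system has slack $2^{d'}$, and its domain has size $P\le(2^{d'})^{2q\kappa}$.

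Again the system does not depend on the batch, and each batch supplies one input. The total value of these inputs is $S(\vec\rho)$. Writing them down takes time $O(W2^{-d'})$. By induction, their total value takes time $O(W2^{-\delta_2d'})+2^{O(d)}$. Since $\delta_2d'\ge\eta d$, we get~\eqref{eq:mixed}.

\paragraph{Total time.}
There are fewer than $r^K\le2^{\eta d}$ non-constant tuples. By~\eqref{eq:mixed}, together they take time $O(W)+2^{O(d)}$. Now add~\eqref{eq:main} and the cost of Lemma~\ref{lem:normal}, and use~\eqref{eq:W} with $r\ge2^{\eta d/K}/2$. The total is
\[
O\bigl(M|\Omega|2^{-\eta d/(2K)}\bigr)+2^{O(d)}.
\]
As $\Delta=\Theta(2^{2d})$, the theorem holds with $\delta=\eta/(4K)$.
\end{proof}

\begin{algorithm}[!ht]
\caption{\textsc{BatchCount}}\label{alg:count}
\begin{algorithmic}
\Require A $(K,g)$-system and a list of inputs
\Ensure The total value of the inputs
\If{$K=1$}
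  \State \Return the sum of all table entries, weighted by fiber sizes
\EndIf
\State Normalize the system by Lemma~\ref{lem:normal}; let $s$ be the contribution of the deleted points
\State Build the blocks $B_{\rho,a}$ by Lemma~\ref{lem:design}, and divide the inputs into batches
\State Add to $s$ the aggregated term of~\eqref{eq:aggregate}, computed by matrix multiplication
\For{each non-constant $\vec\rho\in[r]^K$}
  \If{two factors on one axis have different indices}
    \State For each $\sigma$, run \textsc{BatchCount} on the system of Case 1 and subtract the result from $s$
  \Else
    \State Run \textsc{BatchCount} on the system of Case 2 and subtract the result from $s$
  \EndIf
\EndFor
\State \Return $s$
\end{algorithmic}
\end{algorithm}

The case of one axis gives an algorithm for probe maps. Theorem~\ref{thm:count} is the case $w=1$ of the next statement, since $m\ge n^{1+\eps}$ means $n\le m^{1-\eps/(1+\eps)}$.

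\begin{corollary}\label{cor:count}
For all $k\ge1$ and $\eps\in(0,1)$ there are $\delta>0$ and $c$ such that the following holds. Given a $(k,w)$-probe map $C$ with $m$ outputs and $n\le m^{1-\eps}$ cells, and $x_1,\dots,x_M\in\Sigma^n$, one can compute $\sum_j\wt(C(x_j))$ deterministically in time $O\bigl(2^{kw}(Mm^{1-\delta}+m^c)\bigr)$.
\end{corollary}

\begin{proof}
Fix a sequence of answers $v\in\Sigma^k$. Let $E_v$ be the set of outputs whose tree returns $1$ after receiving these answers. Let $\pi_i^v(e)$ be the address that the tree of output $e$ reads after receiving $v_1,\dots,v_{i-1}$. An input follows exactly one path in each tree, so
\[
\wt(C(x))=\sum_{v\in\Sigma^k}\ \sum_{e\in E_v}\ \prod_{i=1}^k\mathbf 1\bigl[x(\pi_i^v(e))=v_i\bigr].
\]
We treat each $v$ separately, and we may assume that $m$ is large. If $|E_v|\le m^{1-\eps/2}$, we evaluate the inner sum directly for every $x_j$. Otherwise, $E_v$ and the maps $\pi_i^v\colon E_v\to[n]$ form a $(k,1)$-system with slack $\Delta=\lfloor m^{\eps/2}\rfloor$ and $|E_v|\le m\le\Delta^{\lceil3/\eps\rceil}$. Each $x_j$ gives the input $Y_i(s)=\mathbf 1[x_j(s)=v_i]$, which can be written in time $O(n)$. Now apply Theorem~\ref{thm:system}.
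\end{proof}

\section{Algorithms for \texorpdfstring{$\NC^0_k$-\Avoid}{NC0-Avoid}}\label{sec:avoid}

We first encode computations by formulas whose constraints look the same at every position. We then show that a compressed assignment to such a formula can be checked without expanding it. Finally, we find a satisfiable formula that has no compressed satisfying assignment.

\begin{definition}[Array formula]
Let $T=2^\tau$. A \emph{move} is one of the following maps on $\{0,\dots,T-1\}$: the identity, $t\mapsto t+1\bmod T$, or $t\mapsto t\oplus2^h$ for some $0\le h<\tau$. An \emph{array formula} of length $T$ has as its variables some arrays $A_1,\dots,A_p\in\bits^T$. It has two kinds of constraints.
\begin{itemize}
\item A \emph{pin} prescribes the value of one entry $A_s(t)$.
\item A \emph{rule} consists of indices $s_1,s_2,s_3$, moves $\mu_1,\mu_2,\mu_3$, and a function $F\colon\bits^3\to\bits$. It requires $F\bigl(A_{s_1}(\mu_1(t)),A_{s_2}(\mu_2(t)),A_{s_3}(\mu_3(t))\bigr)=0$ for every $t$.
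\end{itemize}
\end{definition}

The next lemma uses the standard method of checking memory by sorting and routing~\cite{GS89,PS94}. In it, the program runs on words of $\tau$ bits and has $T$ memory cells. Initially cell $0$ holds the input length $|z|$, cells $1,\dots,|z|$ hold the bits of $z$, and all other cells hold zero.

\begin{lemma}\label{lem:formula}
Given a nondeterministic program $\Pi$, a number $T=2^\tau\ge8$, and a string $z$ with $|z|\le T/4$, one can construct in time $(|z|+1)\cdot\poly(\tau,|\Pi|)$ an array formula of length $T$ with the following properties.
\begin{enumerate}
\item[(1)] It has $\poly(\tau,|\Pi|)$ arrays and rules, and $O((|z|+1)\tau)$ pins.
\item[(2)] If $\Pi$ accepts $z$ within $T/2$ steps, then the formula is satisfiable.
\item[(3)] If the formula is satisfiable, then $\Pi$ accepts $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
View the entries of all arrays at position $t$ as one record with several fields. Suppose a circuit of size $\poly(\tau,|\Pi|)$ tests a condition on the records at $t$ and $\mu(t)$, for a move $\mu$. We can impose this condition for all $t$ by adding one array and one rule for each gate, and one rule for the output. Give each record an index field, pin it to $0$ at position $0$, and require it to increase by $1$ modulo $T$. Conditions may now depend on $t$ as well.

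Each record also holds a \emph{state}, which consists of the program counter and the registers, and an \emph{access}. An access consists of an address, a time, a type (load or store), and a value. We require its time to equal $t$. The accesses at $t=0,\dots,|z|$ are pinned to the stores that write the input into memory. The state at $|z|+1$ must be initial, and the state at $T-1$ must be accepting.

For $|z|<t<T-1$, the access at $t$ and the state at $t+1$ must result from one legal step from the state at $t$. Here a load returns whatever its value field contains, and a halted machine keeps its state. A step that does not touch memory makes a dummy load from cell $0$, and so does the last record. This leaves room for $T-2-|z|\ge T/2$ steps.

It remains to ensure that loads return the correct values. By Bene\v{s}'s theorem~\cite{Ben65}, every permutation of the $T$ positions is a product of $2\tau-1$ stages with the fixed dimensions $h=0,1,\dots,\tau-1,\dots,1,0$. A stage of dimension $h$ either swaps or keeps each pair $\{t,t\oplus2^h\}$. Add one access field for each stage. On each pair of that stage, require the two new accesses to equal the two previous ones in some order. The final sequence of accesses can then be any permutation of the original sequence, and nothing else.

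Require the final sequence to be sorted by address and then by time. In this sequence, a load that is immediately preceded by an access to the same address must have the value of that access. Any other load must have value $0$. These conditions involve adjacent records only. They hold exactly when every load returns the value last stored at its address, or $0$ if nothing was stored there. Properties (2) and (3) follow. We used $O(\tau)$ circuits, which gives (1) and the construction time.
\end{proof}

Now fix $k\ge1$ and a rational $\eps\in(0,1)$. Let $\delta$ and $c$ be given by Corollary~\ref{cor:count} for $3k$ and $\eps/2$. We may take $\delta\le\eps/2$ to be rational and $c\ge1$ to be an integer. For a sufficiently large power of two $m$, set
\begin{equation}\label{eq:params}
n=\lfloor m^{1-\eps}\rfloor,\qquad w=\Bigl\lfloor\frac{\delta\log m}{6k}\Bigr\rfloor,\qquad M=m^c,\qquad T=mM,\qquad \Lambda=\lceil Tm^{-\delta/3}\rceil .
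\end{equation}
From here on, $\Ot$ hides factors polynomial in $\log m$.

We cut an array $A\in\bits^T$ into $M$ \emph{rows}, where row $j$ is $(A(jm+e))_{0\le e<m}$. A \emph{compressed assignment} to a formula with $p$ arrays consists of a $(k,w)$-probe map $C\colon\Sigma^n\to\bits^m$ and strings $x_{s,j}\in\Sigma^n$ for $s\in[p]$ and $0\le j<M$. It stands for the assignment in which row $j$ of $A_s$ is $C(x_{s,j})$. If $p\le\poly(\log m)$, then its length in bits is
\begin{equation}\label{eq:length}
O\bigl(m2^{kw}\log m+pMnw\bigr)=\Ot\bigl(Tm^{-\delta/2}\bigr),
\end{equation}
which is at most $\Lambda$ for large $m$.

\begin{lemma}\label{lem:verify}
Given an array formula of length $T$ and a compressed assignment, one can check each pin in time $\Ot(1)$ and each rule in time $\Ot(Tm^{-\delta/2})$, deterministically.
\end{lemma}

\begin{proof}
A single array entry is recovered by following one decision tree. This handles the pins. It also lets us check a rule directly at the $M$ positions $jm+e$ with $e=m-1$.

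On the other positions, every move $\mu$ acts on rows and columns separately. That is, there are maps $\mu'$ and $\mu''$ with
\[
\mu(jm+e)=\mu'(j)\,m+\mu''(e)\qquad\text{for all $j$ and all $e<m-1$.}
\]
Indeed, adding $1$ changes only $e$. Flipping a bit changes only $e$ or only $j$, since $m$ is a power of two.

Given a rule, define $C'\colon\Sigma^{3n}\to\bits^m$ by $C'_{m-1}=0$ and
\[
C'_e(y_1,y_2,y_3)=F\bigl(C_{\mu_1''(e)}(y_1),\,C_{\mu_2''(e)}(y_2),\,C_{\mu_3''(e)}(y_3)\bigr)\qquad\text{for }e<m-1.
\]
This is a $(3k,w)$-probe map with $3n\le m^{1-\eps/2}$ cells. The number of remaining positions at which the rule fails is exactly
\[
\sum_{j=0}^{M-1}\wt\Bigl(C'\bigl(x_{s_1,\mu_1'(j)},\,x_{s_2,\mu_2'(j)},\,x_{s_3,\mu_3'(j)}\bigr)\Bigr).
\]
Writing down $C'$ and its $M$ inputs takes time $\Ot(m2^{3kw}+Mn)$. By Corollary~\ref{cor:count}, the sum takes time $O(2^{3kw}(Mm^{1-\delta}+m^c))$. Both bounds are $\Ot(Tm^{-\delta/2})$, because $2^{3kw}\le m^{\delta/2}$ and $M=m^c\ge m$.
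\end{proof}

We are ready to construct the hitting set.

\begin{theorem}\label{thm:hitting}
For all $k\ge1$ and $\eps\in(0,1)$ there are $\gamma>0$ and an $\FP^\NP$ algorithm that, on input $1^m$, outputs a nonempty set $H_m\subseteq\bits^m$ with the following property. For all sufficiently large $m$, every $(k,w)$-probe map $C$ with $m$ outputs, at most $m^{1-\eps}$ cells, and $w\le\gamma\log m$ satisfies $H_m\not\subseteq\Range(C)$.
\end{theorem}

\begin{proof}
We may assume that $\eps$ is rational. We may also assume that $m$ is large, since for small $m$ the algorithm can output $\{0^m\}$. Suppose first that $m$ is a power of two, and use the parameters~\eqref{eq:params}. It suffices to defeat maps with exactly these values of $n$ and $w$. This gives the claim with $\gamma=\delta/(6k)$.

For a program $\Pi$ and a string $u$ with $|u|\le\Lambda$, let $\Phi(\Pi,m,u)$ be the formula of length $T$ that Lemma~\ref{lem:formula} builds for $\Pi$ on the input $z=(\Pi,m,u)$. Define a deterministic algorithm $\textsc{Check}(\Pi,m,u,v)$ for $v\in\bits^\Lambda$. It constructs $\Phi(\Pi,m,u)$ and parses a prefix of $v$ as a compressed assignment, rejecting if this fails. It then uses Lemma~\ref{lem:verify} to accept exactly when the assignment satisfies the formula. For any fixed $\Pi$, there are $\Ot(\Lambda)$ pins and $\Ot(1)$ rules, so \textsc{Check} runs in time $\Ot(\Lambda)$.

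Write $\emptyset$ for the empty string. Let $\Pi^*$ be the following nondeterministic program, whose input is a triple $(\Pi,m,u)$.
\begin{itemize}
\item If $|u|<\Lambda$, guess $v_0,v_1\in\bits^\Lambda$. Accept if and only if both $\textsc{Check}(\Pi,m,u0,v_0)$ and $\textsc{Check}(\Pi,m,u1,v_1)$ accept.
\item If $|u|=\Lambda$, accept if and only if $\textsc{Check}(\Pi,m,\emptyset,u)$ rejects.
\end{itemize}
The text of $\Pi^*$ depends only on $k$ and $\eps$, so we may pass it to $\Pi^*$ as the argument $\Pi$. Write $\Phi_u=\Phi(\Pi^*,m,u)$.

On input $(\Pi^*,m,u)$, the program handles integers of $O(\log m)$ bits, which take a constant number of words of $\tau=\log T$ bits. Its input length, running time, and memory are all $\Ot(\Lambda)=o(T)$. So Lemma~\ref{lem:formula} applies, and $\Phi_u$ is satisfiable if and only if $\Pi^*$ accepts $(\Pi^*,m,u)$.

Call $u$ \emph{easy} if some compressed assignment satisfies $\Phi_u$. By~\eqref{eq:length}, this holds if and only if $\textsc{Check}(\Pi^*,m,u,v)$ accepts for some $v\in\bits^\Lambda$. In particular, one $\NP$ query decides whether $u$ is easy. The definitions give three facts.
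\begin{enumerate}
\item[(a)] If $u$ is easy, then $\Phi_u$ is satisfiable.
\item[(b)] If $|u|<\Lambda$, then $\Phi_u$ is satisfiable if and only if $u0$ and $u1$ are both easy.
\item[(c)] If $|u|=\Lambda$, then $\Phi_u$ is satisfiable if and only if $\textsc{Check}(\Pi^*,m,\emptyset,u)$ rejects.
\end{enumerate}

We claim that $\emptyset$ is not easy. If it were, then by (a), (b), and induction on $|u|$, every string of length at most $\Lambda$ would be easy. By (a) and (c), $\textsc{Check}(\Pi^*,m,\emptyset,u)$ would then reject every $u\in\bits^\Lambda$. This says that $\emptyset$ is not easy, a contradiction. The claim and (c) also show that $\Phi_u$ is satisfiable whenever $|u|=\Lambda$.

Now run Algorithm~\ref{alg:hit}. The string $u$ is never easy during the loop. When the loop ends, either $|u|=\Lambda$ or both $u0$ and $u1$ are easy. In either case $\Phi_u$ is satisfiable. The formula has $\poly(m)$ variables, so the oracle finds a satisfying assignment bit by bit. The whole algorithm takes time $\poly(m)$.

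Suppose that $H_m\subseteq\Range(C)$ for a $(k,w)$-probe map $C$ with $n$ cells. Then $C$ and one preimage of each row form a compressed assignment that satisfies $\Phi_u$. This is impossible, because $u$ is not easy.

Finally, let $m$ be arbitrary, and let $m_0$ be the largest power of two that is at most $m$. Run the construction for $m_0$ and $\eps/2$, and pad its strings with zeros. For large $m$ we have $m^{1-\eps}\le m_0^{1-\eps/2}$ and $\log m\le2\log m_0$. After halving $\gamma$, the first $m_0$ outputs of any map allowed in the theorem therefore miss one of the unpadded strings.
\end{proof}

\begin{algorithm}[!ht]
\caption{\textsc{HittingSet}}\label{alg:hit}
\begin{algorithmic}
\Require $1^m$, where $m$ is a sufficiently large power of two
\Ensure A set $H_m\subseteq\bits^m$ as in Theorem~\ref{thm:hitting}
\State $u\gets\emptyset$
\While{$|u|<\Lambda$ and at least one of $u0$, $u1$ is not easy}
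  \State Replace $u$ by the first of $u0$, $u1$ that is not easy
\EndWhile
\State Find a satisfying assignment $A_1,\dots,A_p$ of $\Phi_u$ with the $\NP$ oracle
\State \Return the set of all rows of $A_1,\dots,A_p$
\end{algorithmic}
\end{algorithm}

The first two theorems of the introduction now follow.

\begin{proof}[Proof of Theorem~\ref{thm:avoid}]
The circuit $C$ is a $(k,1)$-probe map with $n\le m^{1-\eps'}$ cells, where $\eps'=\eps/(1+\eps)$. If $m$ is below a fixed constant, solve the instance by brute force. Otherwise, compute the set $H_m$ of Theorem~\ref{thm:hitting} for $k$ and $\eps'$. For each $y\in H_m$, ask the oracle whether $y\in\Range(C)$. Output the first $y$ for which the answer is no.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ds}]
Let $H_m=\{y_0,\dots,y_{N-1}\}$ be given by Theorem~\ref{thm:hitting} for $k=t$ and $\eps$. Read $x\in\bits^n$ as an integer, and define $f(x)=y_{x\bmod N}$. Then $f\in\FP^\NP$. Since $N=\poly(n)$, we have $\Range(f)=H_m$ for large $n$. The lower bound is now the conclusion of Theorem~\ref{thm:hitting}.

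For the second part, fix a standard enumeration of deterministic Turing machines with a $\mathsf{SAT}$ oracle. Run the first $\lceil\log n\rceil$ of them on $1^m$ for $n^{\lceil\log n\rceil}$ steps each. Let $H$ consist of $0^m$ and all the $m$-bit strings in the lists that they output. Define $f$ from $H$ as before. This takes time $n^{O(\log n)}$, and $\Range(f)=H$ for large $n$ because $|H|\le2^n$. For any fixed $t$ and $\eps$ and all large $n$, the machine of Theorem~\ref{thm:hitting} is among those simulated, and it finishes in time. Hence $\Range(f)$ contains its output, and the same lower bound holds.
\end{proof}

\begin{thebibliography}{ALPPW26}

\bibitem[AC19]{AC19}
Josh Alman and Lijie Chen.
\newblock Efficient construction of rigid matrices using an NP oracle.
\newblock In {\em FOCS}, 2019.

\bibitem[Alm21]{Alm21}
Josh Alman.
\newblock Kronecker products, low-depth circuits, and matrix rigidity.
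\newblock In {\em STOC}, 2021. arXiv:2102.11992.

\bibitem[ALPPW26]{ALPPW26}
Josh Alman, Baitian Li, Neha Pant, Kevin Pratt, and Ryan Williams.
\newblock Finding hypercliques faster than brute force.
\newblock arXiv:2611.05082, 2026.

\bibitem[Ben65]{Ben65}
V\'aclav~E. Bene\v{s}.
\newblock {\em Mathematical Theory of Connecting Networks and Telephone Traffic}.
\newblock Academic Press, 1965.

\bibitem[BHPT20]{BHPT20}
Amey Bhangale, Prahladh Harsha, Orr Paradise, and Avishay Tal.
\newblock Rigid matrices from rectangular PCPs.
\newblock In {\em FOCS}, 2020.

\bibitem[CHLR23]{CHLR23}
Yeyuan Chen, Yizhi Huang, Jiatu Li, and Hanlin Ren.
\newblock Range avoidance, remote point, and hard partial truth table via satisfying-pairs algorithms.
\newblock In {\em STOC}, 2023.

\bibitem[CIMY26]{CIMY26}
Timothy~M. Chan, Reina Itakura, Zhiyuan Ma, and Yuancheng Yu.
\newblock The 3-uniform hyperclique hypothesis is false.
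\newblock arXiv:2611.06813, 2026.

\bibitem[CLW20]{CLW20}
Lijie Chen, Xin Lyu, and Ryan Williams.
\newblock Almost-everywhere circuit lower bounds from non-trivial derandomization.
\newblock In {\em FOCS}, 2020.

\bibitem[Fis26]{Fis26}
Nick Fischer.
\newblock The hyperclique hypothesis is false.
\newblock arXiv:2611.03880, 2026.

\bibitem[FS16]{FS16}
Lance Fortnow and Rahul Santhanam.
\newblock New non-uniform lower bounds for uniform classes.
\newblock In {\em CCC}, 2016.

\bibitem[GGNS23]{GGNS23}
Karthik Gajulapalli, Alexander Golovnev, Satyajeet Nagargoje, and Sidhant Saraogi.
\newblock Range avoidance for constant-depth circuits: Hardness and algorithms.
\newblock In {\em RANDOM}, 2023.

\bibitem[GLW22]{GLW22}
Venkatesan Guruswami, Xin Lyu, and Xiuhan Wang.
\newblock Range avoidance for low-depth circuits and connections to pseudorandomness.
\newblock In {\em RANDOM}, 2022.

\bibitem[GLY26]{GLY26}
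Venkatesan Guruswami, Xin Lyu, and Weiqiang Yuan.
\newblock Cell-probe lower bounds via semi-random CSP refutation: Simplified and the odd-locality case.
\newblock In {\em SODA}, 2026. arXiv:2507.22265.

\bibitem[GS89]{GS89}
Yuri Gurevich and Saharon Shelah.
\newblock Nearly linear time.
\newblock In {\em Logic at Botik}, 1989.

\bibitem[HLZ26]{HLZ26}
Shengtang Huang, Xin Li, and Yan Zhong.
\newblock Range avoidance and remote point: New algorithms and hardness.
\newblock In {\em ITCS}, 2026.

\bibitem[HP98]{HP98}
Xiaohan Huang and Victor~Y. Pan.
\newblock Fast rectangular matrix multiplication and applications.
\newblock {\em Journal of Complexity}, 14(2):257--299, 1998.

\bibitem[KKMP21]{KKMP21}
Robert Kleinberg, Oliver Korten, Daniel Mitropolsky, and Christos Papadimitriou.
\newblock Total functions in the polynomial hierarchy.
\newblock In {\em ITCS}, 2021.

\bibitem[Kor21]{Kor21}
Oliver Korten.
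\newblock The hardest explicit construction.
\newblock In {\em FOCS}, 2021.

\bibitem[KPI25]{KPI25}
Oliver Korten, Toniann Pitassi, and Russell Impagliazzo.
\newblock Stronger cell probe lower bounds via local PRGs.
\newblock In {\em FOCS}, 2025.

\bibitem[LR83]{LR83}
Grazia Lotti and Francesco Romani.
\newblock On the asymptotic complexity of rectangular matrix multiplication.
\newblock {\em Theoretical Computer Science}, 23:171--185, 1983.

\bibitem[LRZ26]{LRZ26}
Xin Li, Hanlin Ren, and Yan Zhong.
\newblock Many proof complexity generators inside one demi-bits generator.
\newblock arXiv:2609.23228, 2026.

\bibitem[Mil93]{Mil93}
Peter~Bro Miltersen.
\newblock The bit probe complexity measure revisited.
\newblock In {\em STACS}, 1993.

\bibitem[NW94]{NW94}
Noam Nisan and Avi Wigderson.
\newblock Hardness vs randomness.
\newblock {\em Journal of Computer and System Sciences}, 49(2):149--167, 1994.

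\bibitem[Pan78]{Pan78}
Victor~Y. Pan.
\newblock Strassen's algorithm is not optimal: Trilinear technique of aggregating, uniting and canceling for constructing fast algorithms for matrix operations.
\newblock In {\em FOCS}, 1978.

\bibitem[PS94]{PS94}
Alexander Polishchuk and Daniel~A. Spielman.
\newblock Nearly-linear size holographic proofs.
\newblock In {\em STOC}, 1994.

\bibitem[RSW22]{RSW22}
Hanlin Ren, Rahul Santhanam, and Zhikun Wang.
\newblock On the range avoidance problem for circuits.
\newblock In {\em FOCS}, 2022.

\bibitem[Sie04]{Sie04}
Alan Siegel.
\newblock On universal classes of extremely random constant-time hash functions.
\newblock {\em SIAM Journal on Computing}, 33(3):505--543, 2004.

\bibitem[Wil13]{Wil13}
Ryan Williams.
\newblock Improving exhaustive search implies superpolynomial lower bounds.
\newblock {\em SIAM Journal on Computing}, 42(3):1218--1244, 2013.

\end{thebibliography}

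\end{document}
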